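\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Strict inequality for the dynamic critical exponent of the two-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Glauber dynamics for the critical Ising model on $\Z^2$ is slower than diffusive by a power. In a box of side length $L$, with any boundary condition, its relaxation time is at least $cL^{2+\delta}$ for some $\delta>0$. The dynamic critical exponent therefore satisfies $z>2$. The best earlier bound we know of is $z\ge 2$.

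The proof adapts the multiscale scheme by which Damron, Hanson and Sosoe bounded the chemical distance in critical percolation. It also uses a second moment estimate for influences along a boundary whose spins are sampled from the critical measure itself.
\end{abstract}

\section{Introduction}
This paper concerns the time that single-site dynamics needs to equilibrate the planar Ising model at its critical temperature. We prove that in a box of side length $L$, this time exceeds the diffusive scale $L^2$ by a power of $L$.

\begin{thm}\label{thm: main}
Let $\mu_L$ be the Ising measure at $\beta_c=\frac12\log(1+\sqrt2)$ on $[-L,L]^2\cap\Z^2$, with free, periodic or any fixed boundary condition. Consider a continuous-time Markov chain, reversible for $\mu_L$, which flips one spin at a time, each at rate at most $1$. Let $\mathrm{gap}_L$ be its spectral gap. There are absolute constants $\delta,c>0$ such that
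\begin{equation}
\mathrm{gap}_L^{-1}\ge cL^{2+\delta}\quad\text{for all }L\ge1.
\end{equation}
\end{thm}

The theorem covers the heat-bath and Metropolis chains, and gives the same lower bound for their mixing times. The \underline{dynamic critical exponent} $z$ is defined by the expected relation $\mathrm{gap}_L^{-1}=L^{z+o(1)}$. No exact value is known. Numerical work gives $z\approx2.167$ \cite{NB}, and the renormalization group has long predicted that $z>2$ below four dimensions \cite{HHM}.

The classical lower bound is $z\ge 7/4$, obtained by using the magnetization as a test function; see \cite{AH,Ho,LS}. Lubetzky and Sly \cite{LS} also proved a polynomial upper bound. The closest earlier result is that of Masaoka, Soejima and Watanabe \cite{MSW}, who proved $z\ge2$ by combining the Simon--Lieb inequality with an inequality of Gosset and Huang \cite{GH}. The value $2$ is a natural barrier. It is the exact exponent for the Gaussian free field, so an improvement has to use a non-Gaussian feature of the model. To our knowledge, Theorem~\ref{thm: main} is the first bound beyond it. Our $\delta$ is very small, and we do not prove that $z$ exists.

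The strategy comes from Damron, Hanson and Sosoe \cite{DHS}, who showed that the shortest crossing of a box in critical percolation is polynomially shorter than the lowest one. They fix a point on a benchmark curve and look, in the annuli around it, for a rare configuration that saves a large factor. They show that such configurations occur in spite of the conditioning on that point. Finally, they iterate on expectations over scales, which turns a constant saving into a power.

Here the benchmark is a straight boundary at a random position, and the quantity to be reduced is a Dirichlet form. The rare configuration is a stretch of boundary that acts as a plus wall. It makes boundaries with different directions nearly orthogonal, so that averaging over the direction saves a large factor. We then choose a new direction on each of a sequence of scales.

Several other ideas are borrowed. Lowering an energy by averaging over curves is the method of random paths \cite{LP}. Averaging over the position of a cut is used in \cite{BCC} to bound spectral gaps from below. Separating two measures by a deficit that recurs on many scales is familiar from \cite{Bo}. All our mixing estimates rest on the correlation inequality of Ding, Song and Sun \cite{DSS}. The main new tool is Theorem~\ref{thm: second}, whose proof is postponed to Section~\ref{sec: second}.

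\section{Outline of the proof}
Steps 1 and 2 explain the exponent $2$. Steps 3 and 4 gain a large constant, and Step 5 converts it into a power.

\begin{enumerate}
\item[Step 1.] \textbf{Test functions from random domains.} Let $F$ be a bounded function of the spins near the origin that is correlated with distant spins. Let $D$ be a random domain around its support, independent of the spins, and let $f$ be the average over $D$ of $\EE[F\mid\sigma_{D^c}]$. Then $f$ has variance of order $1$. The spin at $x$ matters only when $x\in\partial D$, and its effect is then bounded by a coefficient $\kappa$ which is submultiplicative over annuli around $x$ (Section~\ref{sec: kappa}). If primes refer to an independent copy of $D$, the Dirichlet form of $f$ is at most a constant times
\begin{equation}\label{eq: outline}
\sum_x\EE\big[\one_{\{x\in\partial D\cap\partial D'\}}\,\kappa\kappa'\big].
\end{equation}
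\item[Step 2.] \textbf{The diffusive benchmark.} Along a straight boundary, the coefficient of an annulus of aspect ratio $m$ has second moment $O(m^{-2})$. A straight boundary at a random position passes through $x$ with probability $O(1/L)$. This gives $L^2\cdot L^{-2}\cdot L^{-2}$ for \eqref{eq: outline}.
\item[Step 3.] \textbf{Damping events.} With positive probability, the coefficient of an annulus of aspect ratio $K$ is $O(K^{-5/3})$, far below $K^{-1}$.
\item[Step 4.] \textbf{Two directions.} Suppose $\partial D$ and $\partial D'$ cross at an angle. Weighting by $\kappa'^2$ does not prevent damping events on $\partial D$, whereas weighting by $\kappa^2$ suppresses them. Hence $\EE[\kappa\kappa']=o(m^{-2})$.
\item[Step 5.] \textbf{Iteration.} We build a boundary that chooses one of about $Q^2$ rational directions each time the scale changes by a factor $M$. On each scale, two copies agree with probability $O(Q^{-2})$, while the use of rational slopes costs $O(Q^{2-2\alpha})$ for some $\alpha>0$. For large $Q$ and $M$, every scale improves the benchmark by a factor $2$.
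\end{enumerate}

\section{Notations}
Let $\PP$ be the unique Gibbs measure at $\beta_c$ on $\{-1,1\}^{\Z^2}$. The symbols $\PP$ and $\EE$ also cover auxiliary randomness, which is always independent of the spins $\sigma$. Distances are Euclidean, $B(x,s)$ is the set of sites within distance $s$ of $x$, and $\partial U$ is the set of sites outside $U$ with a neighbor in $U$. Paths are nearest-neighbor paths.

For $R\subset\Z^2$, write $\PP_R=\PP(\cdot\mid\sigma_R)$, and define $\EE_R$, $\Var_R$ and $\Cov_R$ accordingly. Sites of $R$ are \underline{pinned} and the others are \underline{free}. Put $\osc G=\sup G-\inf G$, with pinned spins held fixed. Let $\nabla_xG$ be the difference between the values of $G$ with $\sigma_x=+$ and with $\sigma_x=-$. Constants $c,C$ are absolute unless arguments are shown, and $a\lesssim b$ means $a\le Cb$.

We use the following known results.
\begin{enumerate}
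\item[(P1)] All finite marginals of $\PP_R$ satisfy the FKG lattice condition, since that condition passes to marginals \cite{KR}. In particular, the usual monotonicity in boundary conditions holds.
\item[(P2)] For a ferromagnetic Ising model on a finite graph, a vertex $o$, a real external field $g$ and a field $h$ with values in $[0,\infty]$, one has \cite{DSS}
\[\langle\sigma_o\rangle_{g+h}-\langle\sigma_o\rangle_{g-h}\le\langle\sigma_o\rangle_{h}-\langle\sigma_o\rangle_{-h}.\]
\item[(P3)] For the critical FK-Ising model in a rectangle of bounded aspect ratio, primal and dual crossings have probability bounded below, uniformly in the size and the boundary condition. Also, $\EE[\sigma_x\sigma_y]$ is comparable to $(1+|x-y|)^{-1/4}$. See \cite{DHN}.
\item[(P4)] In discrete approximations of a bounded simply connected domain with Dobrushin boundary conditions, the critical Ising interface converges to chordal $\mathrm{SLE}_3$ \cite{CDHKS}. The probability that $\mathrm{SLE}_3$ from corner to corner of a unit half-disc comes within distance $\epsilon$ of the midpoint of the diameter is $O(\epsilon^{5/3})$ \cite{AK}.
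\end{enumerate}

\section{Definition of $\kappa$}\label{sec: kappa}
\begin{df}
Let $U,W$ be disjoint finite sets, from which pinned sites are discarded. Put $p(\eta,\zeta)=\PP_R(\sigma_U=\eta,\sigma_W=\zeta)$, and
\[\Delta_R(U,W)=\log\frac{p(+,+)\,p(-,-)}{p(+,-)\,p(-,+)},\qquad\kappa_R(U,W)=\tanh\frac{\Delta_R(U,W)}4.\]
The \underline{shell} of radius $t$ around $x$ is $B(x,t+1)\setminus B(x,t)$. For $t>s$, let $\kappa_R(x;s,t)$ be the coefficient $\kappa_R$ between $B(x,s)$ and this shell. For $t\le s$, set $\kappa_R(x;s,t)=1$.
\end{df}

Factors of $p$ that involve only $\eta$ or only $\zeta$ cancel in $\Delta_R$. By the Markov property, $\kappa_R(x;s,t)$ is therefore \underline{local}: it depends only on the part of $R$ in $B(x,t+1)\setminus B(x,s-1)$, and on the spins at those sites of this part that have a free neighbor.

\begin{lma}\label{lem: basic}
\begin{enumerate}
\item[(a)] All ratios $p(\eta,\zeta)p(\eta',\zeta')/(p(\eta,\zeta')p(\eta',\zeta))$ are at most $e^{\Delta_R(U,W)}$. The coefficient $\kappa_R(U,W)$ increases with $U$ and $W$.
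\item[(b)] If $S$ separates $U$ from $W$ in $\Z^2\setminus R$, then $\kappa_R(U,W)\le\kappa_R(U,S)\kappa_R(S,W)$. In particular, for $s\le t$ and $t+1\le t'\le u$,
\[\kappa_R(x;s,u)\le\kappa_R(x;s,t)\,\kappa_R(x;t',u).\]
\item[(c)] If $G$ is a function of $\sigma_W$ and $G'$ is a function of $\sigma_U$, then
\[\osc\EE_R[G\mid\sigma_U]\le\kappa_R(U,W)\osc G,\qquad|\Cov_R(G,G')|\le\kappa_R(U,W)\osc G\osc G'.\]
\end{enumerate}
\end{lma}
\begin{proof}
Put $\mathcal L(\zeta)=\log(p(+,\zeta)/p(-,\zeta))$, which is increasing by (P1). If $\zeta\ge\zeta'$, the function $\eta\mapsto\log(p(\eta,\zeta)/p(\eta,\zeta'))$ is increasing too, so its oscillation is $\mathcal L(\zeta)-\mathcal L(\zeta')$. For general $\zeta,\zeta'$, we can pass through either $\zeta\wedge\zeta'$ or $\zeta\vee\zeta'$. This bounds the oscillation by each of
\[\mathcal L(\zeta)+\mathcal L(\zeta')-2\mathcal L(\zeta\wedge\zeta')\quad\text{and}\quad2\mathcal L(\zeta\vee\zeta')-\mathcal L(\zeta)-\mathcal L(\zeta').\]
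Their average is at most $\mathcal L(+)-\mathcal L(-)=\Delta_R(U,W)$.

Thus $\Delta_R(U,W)$ is the diameter of the positive matrix $p$ in Hilbert's projective metric. Summing over some spins cannot increase this diameter, and (a) follows. By Birkhoff's theorem, $\kappa_R(U,W)$ is the contraction ratio of $p$. It is submultiplicative under matrix products, and it dominates the total variation distance between normalized rows; see \cite{Bi} and \cite[Chapter 3]{Se}. The first fact and the Markov property give (b), and the second gives (c).
\end{proof}

\begin{lma}\label{lem: mixing}
The following bounds hold uniformly in $R$ and $\sigma_R$, for $s,\rho\ge1$.
\begin{enumerate}
\item[(a)] There is an absolute $\alpha>0$ such that $\kappa_R(x;s,t)\lesssim(s/t)^\alpha$.
\item[(b)] If $\diam U\le\lambda s$ and $\dist(U,W)\ge s$, then $\Delta_R(U,W)\le C(\lambda)$. Consequently, if $G\ge0$ depends on $\sigma_U$ and $G'\ge0$ depends on the spins at distance at least $s$ from $U$, then $\EE_R[GG']$ is within a factor $C(\lambda)$ of $\EE_R[G]\EE_R[G']$.
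\item[(c)] Suppose that $W$ separates $U$ from infinity in $\Z^2\setminus R$, and that the free sites it encloses lie in a strip of width $4\rho$. If $\diam U\le4\rho$ and $\dist(U,W)\ge\Lambda\rho/2$, then $\kappa_R(U,W)\lesssim e^{-c\Lambda}$.
\end{enumerate}
\end{lma}
\begin{proof}
Suppose first that $W$ separates $U$ from infinity. Consider the graph of free sites enclosed by $W$, with $U$ merged into a vertex $o$ and $W$ merged into a vertex $o'$. The pinned spins act as an external field. Add a field at $o$, chosen so that the means of $\sigma_o$ given $\sigma_{o'}=\pm$ are $\pm\tanh(\Delta_R(U,W)/4)$. Applying (P2) with $h=\infty$ at $o'$ and $h=0$ elsewhere, we get
\[\kappa_R(U,W)\le\langle\sigma_o\sigma_{o'}\rangle_0.\]
The right side is the probability that $U$ is connected to $W$ in the critical FK-Ising model on this graph.

Adding edges and wiring boundaries only increase the FK measure. By (P3), an annulus of aspect ratio $2$ that avoids $U\cup W$ is thus crossed with conditional probability at most $1-c$, given the edges outside it. This proves (a). In (c), a connection from $U$ to $W$ travels along the strip in one of two directions. It therefore crosses every member of one of two fixed families of $c\Lambda$ disjoint annuli, with radii $3\rho$ and $6\rho$.

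For (b), bounded values of $s$ are covered by finite energy. Otherwise, Lemma~\ref{lem: basic}(b) lets us replace $W$ by the boundary of the $s/2$-neighborhood of $U$. The connection is then blocked by $C(\lambda)$ dual crossings of rectangles of size comparable to $s$, so (P3) and the FKG inequality give $\kappa_R\le1-c(\lambda)$. The statement about $G$ and $G'$ follows from Lemma~\ref{lem: basic}(a).
\end{proof}

\begin{lma}\label{lem: harnack}
Let $s\ge1$ and $t>3s$.
\begin{enumerate}
\item[(a)] If $G$ depends only on the spins outside $B(x,3s)$, then
\[\big(\osc\EE_R[G\mid\sigma_{B(x,s)}]\big)^2\lesssim\Var_R\big(\EE_R[G\mid\sigma_{B(x,3s)}]\big).\]
\item[(b)] Let $\PP^\pm$ be $\PP_R$ conditioned on the free spins in the shell of radius $t$ being $\pm$. Then $\kappa_R(x;s,t)$ is at most $C$ times the total variation distance between the laws of $\sigma_{B(x,3s)}$ under $\PP^+$ and $\PP^-$.
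\end{enumerate}
\end{lma}
\begin{proof}
If $G'$ depends only on the spins outside $B(x,2s)$, Lemma~\ref{lem: mixing}(b) gives
\begin{equation}\label{eq: harnack}
\big|\EE_R[G'\mid\sigma_{B(x,s)}]-\EE_RG'\big|\lesssim\EE_R|G'-\EE_RG'|.
\end{equation}
For (a), take $G'=\EE_R[G\mid\sigma_{B(x,3s)}]$. For (b), use \eqref{eq: harnack} under $\PP^-$, with $G'$ the density of $\PP^+$ with respect to $\PP^-$ on $B(x,3s)$. It shows that the corresponding density on $B(x,s)$ differs from $1$ by at most $C$ times the total variation distance. The logarithm of the ratio of two values of this density is $\Delta_R$, and (b) follows.
\end{proof}

\section{Straight fronts}\label{sec: fronts}
\begin{df}\label{def: front}
Let $H$ be a half-plane with inward unit normal $\nu$, and let $r\ge10$. An \underline{$r$-front} is a random set $D\subset\Z^2$, independent of $\sigma$, such that
\begin{enumerate}
\item $D$ contains $H\cap\Z^2$ and lies within distance $r$ of $H$;
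\item $D\cap A$ and $D\cap A'$ are independent whenever $\dist(A,A')>r$;
\item the law of $D$ is invariant under a nonzero lattice translation that is parallel to $\partial H$ and has length at most $r$.
\end{enumerate}
We pin $R=\Z^2\setminus D$. A site $x$ and a radius $s$ are \underline{admissible} if $\dist(x,\partial H)\le r$ and $s\ge10r$. The \underline{height} of a point is its signed distance from $\partial H$ in the direction $\nu$.
\end{df}

\begin{thm}\label{thm: second}
There is an absolute constant $C$ such that for every front, all admissible $x,s$ and all $t\ge s$,
\[\EE\big[\kappa_R(x;s,t)^2\big]\le C(s/t)^2.\]
\end{thm}

This is proved in Section~\ref{sec: second}. We now show that $\kappa_R$ can be much smaller than $s/t$. The next proposition is the only place where conformal invariance is used.

\begin{prop}\label{prop: damping}
Given $\epsilon>0$ and $\nu$, there are $K\ge100$, $q_0>0$ and $s_0$ with the following property. For every deterministic $D$ satisfying item 1 of Definition~\ref{def: front}, and all admissible $x,s$ with $s\ge s_0$,
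\[\PP\big(\kappa_R(x;s,Ks)\le\epsilon/K\big)\ge q_0.\]
\end{prop}
\begin{proof}
Let $E$ be the event that a minus path in $D$ joins $B(x,3s)$ to the complement of $B(x,Ks/2)$. Define $\PP^\pm$ as in Lemma~\ref{lem: harnack}, with $t=Ks$, and put $\pi=\PP^-(E)$. This is a function of the spins in $T=\partial D\cap B(x,Ks+1)$.

Under $\PP^-$, reveal the minus cluster of the shell in $D$. If it misses $B(x,3s)$, then the conditional law on $B(x,3s)$ dominates the law under $\PP^+$. By (P1), the total variation distance between these two laws on $B(x,3s)$ is attained at an increasing event, so it is at most $\pi$. Lemmas~\ref{lem: harnack}(b) and~\ref{lem: mixing}(b) now give
\[\kappa_R(x;s,Ks)\lesssim\pi\lesssim\PP_R(E).\]

Let the wall be the set of sites of $B(x,2Ks)$ with height at most $-s$. It is contained in $R$. Let $A$ be the event that all its spins are plus. Then $\EE[\pi\mid A]\lesssim\PP(E\mid A)$.

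To bound the last probability, consider the half-disc of radius $Ks/4$ that stands on the wall and is centered at the point below $x$. On $E$, a minus path joins $B(x,3s)$ to its curved boundary. This becomes more likely if we pin the curved boundary to minus, and it then forces the Dobrushin interface to come within $6s$ of the center. By (P4), $\PP(E\mid A)\lesssim K^{-5/3}$ once $s\ge s_0(K,\nu)$.

Markov's inequality shows that $\pi\le CK^{-5/3}$ with probability at least $1/2$ given $A$. The set $T$ has diameter at most $3Ks$ and lies at distance at least $s/2$ from the wall. By Lemma~\ref{lem: mixing}(b), the same event has unconditional probability at least some $q_0(K)>0$. It remains to take $K$ large.
\end{proof}

\begin{prop}\label{prop: orthogonal}
Given $\eta>0$ and non-parallel unit vectors $\nu,\nu'$, there is $m_0$ with the following property. Let $D,D'$ be independent $r$-fronts with normals $\nu,\nu'$, and let $x,s$ be admissible for both. Then for $t,t'\ge m_0s$,
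\[\EE\big[\kappa_R(x;s,t)\,\kappa_{R'}(x;s,t')\big]\le\eta\,\frac{s^2}{tt'}.\]
\end{prop}
\begin{proof}
Call the two factors $Y$ and $Y'$, and let $\phi\in(0,1]$ be the sine of the angle between $\partial H$ and $\partial H'$. Fix $\epsilon\in(0,1)$ and take $K,q_0,s_0$ from Proposition~\ref{prop: damping}. For $j\ge1$, put
\[s_j=(10K)^j\max(s_0,100/\phi)\,s,\qquad E_j=\{\kappa_R(x;s_j,Ks_j)\le\epsilon/K\}.\]
Given $D$, the event $E_j$ depends only on the spins in the set $T_j$ of sites of $B(x,Ks_j+1)\setminus B(x,s_j-1)$ within $2r$ of $\partial H$. Let $T_j^+$ be the $\phi s_j/4$-neighborhood of $T_j$. The set $T_j^+\cup\partial T_j^+$ is contained in $B(x,2Ks_j-2)\setminus B(x,s_j/2+2)$, and these annuli are disjoint. It is also at distance more than $2r$ from $\partial H'$. So $Y'$ does not depend on its spins.

Let $p_j$ be the conditional probability of $E_j$ given $D$, $D'$ and the spins outside $T_j^+$. By Proposition~\ref{prop: damping} and Lemma~\ref{lem: mixing}(b), $p_j\ge q$ for some $q=q(\epsilon,\nu,\nu')\in(0,1)$. Take independent uniform variables $\xi_j$ on $[0,1]$, and say that $j$ is \underline{marked} if $E_j$ occurs and $\xi_jp_j\le q$. Then $j$ is marked with conditional probability exactly $q$ given $D$, $D'$, the spins outside $T_j^+$ and $(\xi_i)_{i\ne j}$. These data determine $Y'$ and all the other marks.

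Put $J=\lceil1/(\epsilon q)\rceil$, and choose $m_0$ so that $m_0s\ge4Ks_J$. By Theorem~\ref{thm: second},
\begin{equation}\label{eq: nomark}
\EE[Y'^2;\text{ no }j\le J\text{ is marked}]=(1-q)^J\EE[Y'^2]\lesssim e^{-1/\epsilon}(s/t')^2.
\end{equation}
On the other hand, if $j\le J$ is marked, Lemma~\ref{lem: basic}(b) gives
\[Y\le\kappa_R(x;s,s_j/2)\cdot\frac\epsilon K\cdot\kappa_R(x;2Ks_j,t).\]
The two coefficients on the right do not depend on the spins in $T_j^+$. They depend on independent parts of $D$, and Lemma~\ref{lem: mixing}(b) decouples their spins up to an absolute constant. Hence, by Theorem~\ref{thm: second},
\begin{equation}\label{eq: mark}
\sum_{j\le J}\EE[Y^2;\ j\text{ is marked}]\lesssim\sum_{j\le J}q\,\frac{\epsilon^2}{K^2}\Big(\frac s{s_j}\Big)^2\Big(\frac{Ks_j}t\Big)^2\lesssim\epsilon\,(s/t)^2.
\end{equation}
Split $\EE[YY']$ according to whether some $j\le J$ is marked, and apply the Cauchy--Schwarz inequality to each part. By \eqref{eq: nomark}, \eqref{eq: mark} and Theorem~\ref{thm: second},
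\[\EE[YY']\lesssim\big(e^{-1/(2\epsilon)}+\epsilon^{1/2}\big)\frac{s^2}{tt'}.\]
The implied constant is absolute, so a small $\epsilon$ completes the proof.
\end{proof}

\section{Iteration}\label{sec: iteration}
This section proves the following estimate, from which Theorem~\ref{thm: main} is derived in Section~\ref{sec: main_proof}.

\begin{prop}\label{prop: main}
There is an integer $M$ such that for each $n\ge1$, with $\rho=M^n$, there is a random set $D$, independent of $\sigma$, with
\[B(0,2\rho)\subset D,\qquad D\cup\partial D\subset B(0,5\rho),\]
and with the following property. If $F$ depends only on the spins in $B(0,\rho/2+1)$, and $f$ is the average over $D$ of $\EE[F\mid\sigma_{D^c}]$, then
\[\sum_x\EE\big[(\nabla_xf)^2\big]\lesssim2^{-n}\rho^{-2}(\osc F)^2.\]
\end{prop}

\subsection{Construction of the domain}
Let $Q\ge2$ and $M\ge1000Q$ be integers, to be chosen, and put $\rho_k=M^k$. Let $\Theta$ be the set of coprime pairs $(a,b)$ with $1\le a,b\le Q$, so that $|\Theta|\ge cQ^2$.

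For $0\le k\le n$ and $y\in\rho_k\Z^2$, sample an independent rectangle $S_{k,y}\subset\mathbb R^2$ around $y$, of \underline{level} $k$ and with \underline{center} $y$. Its sides are parallel and perpendicular to a uniformly chosen $\theta\in\Theta$. The distances from $y$ to its four sides are independent and uniform on $[2\rho_k,3\rho_k]$. For $A\subset\mathbb R^2$, define
\[\mathcal T_k(A)=\bigcup\{S_{k,y}:\dist(y,A)\le\rho_k\},\qquad\mathcal D_k=\mathcal T_0\circ\dots\circ\mathcal T_{k-1}.\]
Set $D_n=S_{n,0}$, $D_k=\mathcal T_k(D_{k+1})$ for $k<n$, and $D=D_0\cap\Z^2$. Thus $D_0=\mathcal D_k(D_k)$ for $1\le k\le n$.

The map $\mathcal T_k$ enlarges a set, by a distance of at most $(1+3\sqrt2)\rho_k$. It follows that
\begin{equation}\label{eq: range}
A\subset\mathcal D_k(A)\subset\{y:\dist(y,A)\le6\rho_{k-1}\}.
\end{equation}
Moreover, whether a point lies in $\mathcal D_k(A)$ is determined by the part of $A$ within $6\rho_{k-1}$ of it, and by the rectangles of level less than $k$ centered within that distance. In particular, $D$ satisfies the inclusions of Proposition~\ref{prop: main}. Also, if $\partial H$ is parallel or perpendicular to a vector of $\Theta$, then $\mathcal D_k(H)\cap\Z^2$ is an $r_k$-front, where
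\[r_k=20Q\rho_{k-1}.\]
Indeed, its law is invariant under all translations in $\rho_{k-1}\Z^2$ parallel to $\partial H$. We put $s_k=10r_k$.

\subsection{Factorization over scales}
Fix a site $x$ and $1\le k\le n$. Consider the lines that extend the sides of the level $k$ rectangles centered within $5\rho_k$ of $x$. There is a bounded number of them. Let $\ell_k$ be the line nearest to $x$, let $\theta_k$ be the orientation of its rectangle, and let $H_k$ be the side of $\ell_k$ not containing $x$. Let $u_k$ be the minimum of $\rho_k/2$ and the distance from $x$ to the second nearest line. Define
\[A_k=\{\dist(x,\ell_k)\le7\rho_{k-1}\},\qquad t_k=\max(s_k,u_k/4),\qquad R_k=\Z^2\setminus\mathcal D_k(H_k),\]
and
\[Z_k=\one_{A_k}\,Q^{-\alpha}\,(t_k/\rho_k)^\alpha\,\kappa_{R_k}(x;s_k,t_k).\]
Let $Z_k'$ be defined in the same way from an independent copy of all the rectangles, with the same spins.

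\begin{lma}\label{lem: factor}
There is an absolute constant $C_1$ such that, for $f$ as in Proposition~\ref{prop: main},
\[\EE\big[(\nabla_xf)^2\big]\le C_1^n(\osc F)^2\prod_{k=1}^n\EE[Z_kZ_k'].\]
\end{lma}
\begin{proof}
Put $R=\Z^2\setminus D$. The function $\EE_RF$ depends on $\sigma_x$ only if $x\in\partial D$, so assume this. Then $x$ is at distance more than $\rho_n$ from the support of $F$. The values of $\EE_RF$ for $\sigma_x=\pm$ are both averages of $\EE_R[F\mid\sigma_{B(x,1)}]$, which does not depend on $\sigma_x$. By Lemma~\ref{lem: basic},
\[|\nabla_x\EE_RF|\le\osc F\prod_{k=1}^n\kappa_R(x;\rho_{k-1},s_k/2)\,\kappa_R(x;s_k,t_k)\,\kappa_R(x;2t_k,\rho_k/2).\]
By Lemma~\ref{lem: mixing}(a), the first and third factors are at most $CQ^{-\alpha}$ and $C(t_k/\rho_k)^\alpha$.

By \eqref{eq: range}, $x$ lies outside $D_k$ but within $7\rho_{k-1}$ of it, so $A_k$ occurs. If $t_k=s_k$, the middle factor is $1$. Otherwise $u_k=4t_k$, and $\ell_k$ is the only one of our lines at distance less than $u_k$ from $x$. Within that distance, $D_k$ therefore coincides with $H_k$. So $R$ and $R_k$ agree on $B(x,t_k+1)$, and the middle factor is $\kappa_{R_k}(x;s_k,t_k)$. We conclude that, whether or not $x\in\partial D$,
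\[|\nabla_x\EE_RF|\le C^n\osc F\prod_kZ_k.\]
Averaging over $D$ and squaring, we get
\[\EE[(\nabla_xf)^2]\le C^{2n}(\osc F)^2\,\EE\prod_kZ_kZ_k'.\]

It remains to factor the expectation. Given the rectangles, $Z_kZ_k'$ depends only on the spins in $B(x,\rho_k)\setminus B(x,100\rho_{k-1})$. Lemma~\ref{lem: mixing}(b) decouples these spins at a cost of $C$ per scale. Next, $Z_k$ involves only rectangles of level at most $k$ centered within $5\rho_k$ of $x$. It does not involve those of level less than $k$ centered within $5\rho_{k-1}$ of $x$, because $s_k-1-6\rho_{k-1}>5\rho_{k-1}$. Different values of $k$ thus use disjoint families of rectangles, and these are independent.
\end{proof}

\subsection{Improvement on one scale}
\begin{lma}\label{lem: onescale}
For every $\eta>0$, there are $Q$ and $M$ such that $\EE[Z_kZ_k']\le\eta M^{-4}$ for all $n$, $k$ and $x$.
\end{lma}
\begin{proof}
Given the orientations, the offsets of our lines are independent, with densities at most $1/\rho_k$. A union bound over lines and pairs of lines gives, for $\theta\in\Theta$ and $t\ge s_k$,
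\[\PP(A_k,\ \theta_k=\theta,\ t_k\le t)\lesssim\frac1{|\Theta|}\cdot\frac1M\cdot\frac t{\rho_k}.\]
Put $w=\one_{A_k}(t_k/\rho_k)^\alpha s_k/t_k$, and note that $s_k/\rho_k=200Q/M$. Summing over dyadic ranges of $t_k$, we obtain
\begin{equation}\label{eq: weight}
\EE[w;\ \theta_k=\theta,\ t_k\le t]\lesssim\frac1{|\Theta|}\cdot\frac Q{M^2}\cdot\Big(\frac t{\rho_k}\Big)^\alpha.
\end{equation}

Condition on the level $k$ rectangles of both copies. On $A_k\cap A_k'$, the sets $R_k$ and $R_k'$ are the complements of independent $r_k$-fronts, for which $x,s_k$ are admissible. By Theorem~\ref{thm: second} and the Cauchy--Schwarz inequality, the conditional expectation of $Z_kZ_k'$ is at most $CQ^{-2\alpha}ww'$.

If $\theta_k\ne\theta_k'$, the lines $\ell_k$ and $\ell_k'$ are not parallel. Given $\eta_1>0$, Proposition~\ref{prop: orthogonal} then improves the bound to $\eta_1Q^{-2\alpha}ww'$, provided $t_k,t_k'\ge m_0s_k$. Since $\Theta$ is finite, $m_0$ depends only on $Q$ and $\eta_1$.

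We apply \eqref{eq: weight} to three cases: equal orientations, the case just described, and $\min(t_k,t_k')<m_0s_k$. This gives
\[\EE[Z_kZ_k']\lesssim Q^{-2\alpha}\,\frac{Q^2}{M^4}\left(\frac1{|\Theta|}+\eta_1+\Big(\frac{m_0Q}M\Big)^\alpha\right).\]
The first term contributes $O(Q^{-2\alpha})M^{-4}$. Choose $Q$ large, then $\eta_1$ small, and then $M$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: main}]
Take $\eta=1/(2C_1)$ in Lemma~\ref{lem: onescale}. By Lemma~\ref{lem: factor}, $\EE[(\nabla_xf)^2]\le2^{-n}\rho^{-4}(\osc F)^2$. Only $O(\rho^2)$ sites $x$ contribute to the sum.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}\label{sec: main_proof}
Let $M$ be as in Proposition~\ref{prop: main}. Bounded values of $L$ are handled by the test function $\sigma_0$. So we may choose $n\ge1$ such that $\rho=M^n$ satisfies $20\rho\le L<20M\rho$. Put
\[F_0=\rho^{-15/8}\sum_{y\in B(0,\rho/4)}\sigma_y,\qquad F=\EE[F_0\mid\sigma_{B(0,\rho/2)^c}],\]
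and let $G$ be the translate of $F_0$ by $(10\rho,0)$. By (P3), $\EE[F_0^2]=\EE[G^2]\lesssim1$ and $\EE[F_0G]\ge c$. By Lemma~\ref{lem: mixing}(b), $|F|\lesssim\EE|F_0|\lesssim1$.

Define $f$ from $F$ as in Proposition~\ref{prop: main}. The support of $G$ is always outside $D$, so
\[\EE[fG]=\EE[FG]=\EE[F_0G]\ge c.\]
Since $\EE G=0$, it follows that $\Var f\ge c$.

The function $f$ depends only on the spins in $B(0,5\rho)$. Their law under $\mu_L$ is a mixture of their laws under $\PP$ given the spins outside $B(0,10\rho)$. By Lemma~\ref{lem: mixing}(b), it has density between $c$ and $C$ with respect to their law under $\PP$. The variational formula for the gap now gives
\[\mathrm{gap}_L\le\frac{\sum_x\mu_L[(\nabla_xf)^2]}{2\Var_{\mu_L}f}\lesssim2^{-n}\rho^{-2}.\]
This proves the theorem with $\delta=1/\log_2M$.\qed

\section{Second moment bound for straight fronts}\label{sec: second}
We prove Theorem~\ref{thm: second}. Moving a front forward reveals a martingale, whose increments bound the influences along the front, apart from cross terms. The cross terms can be estimated by the quantity we are trying to bound, and this leads to a recursion.

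Let $X_0(m)$ be the supremum of $m^2\EE[\kappa_R(x;s,ms)^2]$ over all fronts and all admissible $x,s$. Let $X(m)$ be the maximum of $1$ and $\sup_{m'\le m}X_0(m')$. This is finite and nondecreasing, and
\begin{equation}\label{eq: X}
\EE[\kappa_R(x;s,t)^2]\le X(t/s)\,(s/t)^2\quad\text{for all }t>0.
\end{equation}
We must show that $X$ is bounded.

\begin{prop}\label{prop: recursion}
There are absolute constants $\Lambda,C_2$ such that for all $m,N\ge100$,
\begin{equation}\label{eq: recursion}
X_0(2\Lambda m)\le C_2\left(N+\sum_{1\le l\le m/(2N)}\frac{X(2lN)^2\,X(m/(lN))}{(lN)^2}\right)+\frac12X(m).
\end{equation}
\end{prop}
\begin{proof}
Fix a front and admissible $x,s$, put $\rho=ms$, and let $\Lambda\ge100$. Choose a period $v$ of the front with $Ns\le|v|\le(N+1)s$, and let $v'$ be a lattice vector nearest to $4.5s\nu$. For integers $0\le i\le m/(2N)$ and $0\le j<m/6$, put
\[x_{ij}=x+iv+jv',\qquad R_j=R+jv'.\]
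Each pair $(R_j,x_{ij})$ has the law of a lattice translate of $(R,x)$. The points $x_{ij}$ lie in $B(x,2\rho)$ and have height at most $\rho$. Since $2r<s/2$,
\begin{equation}\label{eq: nested}
R_j\cup B(x_{ij},3s)\subset R_{j+1}.
\end{equation}

\paragraph{Reduction to two fixed functions.}
Take the segment of length $2\Lambda\rho$ at height $3\rho$ that is centered above $x$, and let $V$ be the set of sites within distance $1$ of it. Define
\[\Psi^\pm=\frac{\PP(\sigma_V=\pm\mid\text{spins at distance more than }\rho/2\text{ from }V)}{\PP(\sigma_V=\pm)}.\]
These functions depend only on sites of height at least $2.4\rho$. By Lemma~\ref{lem: mixing}(b), they lie between $c(\Lambda)$ and $C(\Lambda)$.

Fix $i,j$, and put $U=B(x_{ij},s)$ and $h_{ij}^\pm=\osc\EE_{R_j}[\Psi^\pm\mid\sigma_U]$. This conditional expectation equals $\PP_{R_j}(\sigma_V=\pm\mid\sigma_U)/\PP(\sigma_V=\pm)$. Therefore
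\[\Delta_{R_j}(U,V)\le C(\Lambda)(h_{ij}^++h_{ij}^-).\]

Join the two ends of the segment perpendicularly to height $-\rho$. Let $W$ be the set of sites outside $V$ within distance $1$ of these two sides. Then $V\cup W$ separates $U$ from the shell of radius $2\Lambda\rho$ around $x_{ij}$ in $\Z^2\setminus R_j$.

Let $\Delta^\pm$ denote $\Delta_{R_j\cup V}(U,W)$ with $\sigma_V=\pm$. The odds of $\sigma_U=+$ against $\sigma_U=-$, given $\sigma_V$, lie between their values given in addition $\sigma_W=-$ and $\sigma_W=+$. Hence
\[\Delta_{R_j}(U,V\cup W)\le\Delta_{R_j}(U,V)+\Delta^++\Delta^-.\]
By Lemma~\ref{lem: mixing}(b), $\Delta^\pm\lesssim1$, so each is comparable to its coefficient $\kappa$. Apply Lemma~\ref{lem: basic}(b) with the shell of radius $\rho$, and then Lemma~\ref{lem: mixing}(c). This gives $\Delta^\pm\lesssim e^{-c\Lambda}\kappa_{R_j}(x_{ij};s,\rho)$. Altogether,
\begin{equation}\label{eq: reduction}
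\kappa_{R_j}(x_{ij};s,2\Lambda\rho)\le C(\Lambda)(h_{ij}^++h_{ij}^-)+Ce^{-c\Lambda}\kappa_{R_j}(x_{ij};s,\rho).
\end{equation}
By \eqref{eq: X}, we may fix $\Lambda$ so large that the last term contributes at most $\frac12X(m)$ when \eqref{eq: reduction} is squared, integrated and multiplied by $(2\Lambda m)^2$. Constants may now depend on $\Lambda$.

\paragraph{The martingale.}
Let $\Psi$ be either of $\Psi^\pm$, and let $h_{ij}$ be the corresponding oscillation. Put
\[G_j=\EE_{R_{j+1}}\Psi-\EE_{R_j}\Psi,\qquad G_{ij}=\EE_{R_j}[\Psi\mid\sigma_{B(x_{ij},3s)}]-\EE_{R_j}\Psi.\]
By Lemma~\ref{lem: harnack}(a), $\EE[h_{ij}^2]\lesssim\EE[G_{ij}^2]$. Given $D$, the $G_j$ are increments of a bounded martingale, so $\sum_j\EE[G_j^2]\lesssim1$. By \eqref{eq: nested}, $\EE[G_jG_{ij}]=\EE[G_{ij}^2]$. Expanding $\EE[(G_j-\sum_iG_{ij})^2]\ge0$ and summing over $j$, we find
\begin{equation}\label{eq: bessel}
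\sum_{i,j}\EE[h_{ij}^2]\lesssim1+\sum_j\sum_{i\ne i'}\big|\EE[G_{ij}G_{i'j}]\big|.
\end{equation}

\paragraph{The cross terms.}
Let $l=|i-i'|\ge1$ and $u=|x_{ij}-x_{i'j}|$, so that $lNs\le u\le\min(2lNs,\rho)$. Put
\[a=\kappa_{R_j}(x_{ij};3s,u/8),\qquad a'=\kappa_{R_j}(x_{i'j};3s,u/8),\qquad b=\kappa_{R_j}(x_{ij};4u,\rho).\]
The function $\Psi$ depends only on sites at distance more than $\rho$ from both points. By Lemma~\ref{lem: basic}, $\osc G_{ij}\lesssim ab$ and $\osc G_{i'j}\lesssim a'b$. The same lemma shows that the coefficient between $B(x_{ij},3s)$ and $B(x_{i'j},3s)$ is at most $aa'$. Hence
\[|\Cov_{R_j}(G_{ij},G_{i'j})|\lesssim a^2a'^2b^2.\]
The variables $a,a',b$ depend on $D$ and $\sigma$ in three regions at mutual distance at least $u/2$. By item 2 of Definition~\ref{def: front}, Lemma~\ref{lem: mixing}(b) and \eqref{eq: X},
\[\big|\EE[G_{ij}G_{i'j}]\big|\lesssim X(u/s)^2\Big(\frac su\Big)^4X(\rho/u)\Big(\frac u\rho\Big)^2\le\frac1{m^2}\cdot\frac{X(2lN)^2\,X(m/(lN))}{(lN)^2}.\]

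There are at least $m^2/(12N)$ pairs $(i,j)$. By \eqref{eq: bessel}, the average of $m^2\EE[h_{ij}^2]$ over these pairs is at most a constant times the parenthesis in \eqref{eq: recursion}. The left side of \eqref{eq: reduction} has the same law for every pair. Averaging its second moment over the pairs proves \eqref{eq: recursion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: second}]
Suppose $\gamma\ge0$ and $X_0(2\Lambda m)\le Cm^\gamma+\frac34X(m)$ for all large $m$. Taking suprema gives $X(m)\le C'm^\gamma+\frac34X(m)$ for all $m\ge1$, and so $X(m)\lesssim m^\gamma$. We use this with four successive choices of $N$ in \eqref{eq: recursion}.
\begin{enumerate}
\item Take $N=m$. The sum is empty, so $X(m)\lesssim m$.
\item Take $N=m^{1/2}$. The sum is at most $C\sum_{l\le m}m/(lN)\lesssim m^{1/2}\log m$, so $X(m)\lesssim m^{3/5}$.
\item Take $N=m^{1/4}$. The sum is at most $Cm^{3/5}\sum_l(lN)^{-7/5}\lesssim m^{1/4}$, so $X(m)\lesssim m^{1/4}$.
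\item The sum is now at most $CX(m)\sum_l(lN)^{-3/2}\lesssim N^{-3/2}X(m)$. Take $N$ to be a constant so large that this contributes at most $\frac14X(m)$ to \eqref{eq: recursion}. Then $X(m)\lesssim1$.\qedhere
\end{enumerate}
\end{proof}

\end{document}
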